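\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Op}{\operatorname{Op}_N}
\newcommand{\TN}{\operatorname{T}_N}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\mathbf e}
\newcommand{\vn}{\mathbf n}
\newcommand{\vv}{\mathbf v}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vk}{\mathbf k}
\newcommand{\sS}{\mathsf S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
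\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quantum limits of cat maps for almost all $N$]{The quantum limits of ergodic cat maps for almost all Planck constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quantum limits of an arbitrary ergodic cat map $A\in\Sp(2g,\Z)$ when the inverse Planck constant $N$ runs through a suitable set of density one. They are exactly the invariant mixtures of measures that are translation invariant along periodic coisotropic subtori. When the whole torus is the only such subtorus, this is quantum unique ergodicity, proved under further assumptions by P.~Kurlberg, A.~Ostafe, Z.~Rudnick and I.~E.~Shparlinski (2024). For the Fourier modes that carry no scars we also obtain an explicit power saving, to which the prime factors $p\le\sqrt N$ of $N$ contribute $p^{-1/12}$ each, whatever the dimension. For $g=1$ the known exponent $1/60$ improves to $1/32$. The proofs are based on the commutation relations between an observable and its time evolution.
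\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cat maps and their quantum limits}
The quantized cat map~\cite{HB} is one of the few chaotic systems for which one can hope to list all limit distributions of the eigenfunctions. We do this for every ergodic cat map, in every dimension, after discarding a set of Planck constants of density zero.

We use the conventions of~\cite{KORS}. Let $A\in\Sp(2g,\Z)$, where the symplectic form is
\[
\omega(\vx,\vy)=\vx_1\cdot\vy_2-\vx_2\cdot\vy_1 .
\]
The matrix $A$ acts on the left on $\TT^{2g}=\R^{2g}/\Z^{2g}$ and on the right on frequencies $\vn\in\Z^{2g}$. It is \emph{ergodic} if none of its eigenvalues is a root of unity.

Put $\e(z)=\exp(2\pi iz)$ and $\e_k(z)=\e(z/k)$. On $\cH_N=L^2((\Z/N\Z)^g)$ we have the unitary operators
\[
(\TN(\vn)\varphi)(\mathbf Q)=\e_{2N}(\vn_1\cdot\vn_2)\,\e_N(\vn_2\cdot\mathbf Q)\,\varphi(\mathbf Q+\vn_1).
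\]
They depend only on $\vn$ modulo $2N$ and satisfy
\begin{equation}\label{eq:weyl}
\TN(\vn)\TN(\vn')=\e_{2N}(\omega(\vn,\vn'))\TN(\vn+\vn').
\end{equation}
Moreover $\TN(N\vn)=(-1)^{N\vn_1\cdot\vn_2}I$, and $\tr\TN(\vn)=0$ unless $\vn\in N\Z^{2g}$. A function $f\in C^\infty(\TT^{2g})$ is quantized as $\Op(f)=\sum_{\vn}\widehat f(\vn)\TN(\vn)$. We always assume that $A\equiv I\bmod 2$. This is used only through the existence of a unitary operator $U=U_N(A)$ with
\begin{equation}\label{eq:egorov}
U^*\TN(\vn)U=\TN(\vn A),\qquad \vn\in\Z^{2g}.
\end{equation}

A measure $\mu$ is a \emph{quantum limit along} a set $\cN$ of positive integers if there are normalized eigenfunctions $\psi_N$ of $U_N(A)$, for infinitely many $N\in\cN$, with
\[
\langle\Op(f)\psi_N,\psi_N\rangle\to\int f\,d\mu,\qquad f\in C^\infty(\TT^{2g}).
\]
Every sequence of eigenfunctions has a subsequence with such a limit, and $\mu$ is an $A$-invariant probability measure~\cite{BDB}. The distance from uniform distribution is measured by
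\[
\Delta_A(f,N)=\max_{\psi,\psi'}\left|\langle\Op(f)\psi,\psi'\rangle-\widehat f(\mathbf 0)\langle\psi,\psi'\rangle\right|,
\]
where $\psi,\psi'$ run over the normalized eigenfunctions of $U_N(A)$.

\subsection{Previous results}
For $g=1$, Kurlberg and Rudnick~\cite{KR} showed that Lebesgue measure is the only quantum limit along a set of density one. Some $N$ have to be excluded because of the scars of~\cite{FND}. Bourgain~\cite{Bou} obtained a rate $N^{-\delta}$ for almost all $N$, and Ostafe, Shparlinski and Voloch~\cite{OSV} showed that any $\delta<1/60$ is admissible.

For general $g$, Kurlberg, Ostafe, Rudnick and Shparlinski~\cite[Theorem~1.2]{KORS} proved that $\Delta_A(f,N)\to0$ along a set of density one under three assumptions: the eigenvalues of $A$ are distinct, their nontrivial ratios are not roots of unity, and $A$ has no nonzero invariant rational isotropic subspace. Their method gives no power saving. Bhakta and Shparlinski~\cite{BS1,BS2} obtained one along the powers of a fixed split prime, with an exponent of size about $1/(2g)$.

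If there is an invariant rational isotropic subspace, then Kelmer~\cite{Kel} constructed eigenfunctions that concentrate on a subtorus. General restrictions on the entropy and the support of quantum limits are given in~\cite{Riv} and~\cite{DJ}.

\subsection{Main results}
We call a subspace $E\subseteq\Q^{2g}$ \emph{admissible} if $\omega$ vanishes on $E$ and $EA^k=E$ for some $k\ge1$. The zero subspace is admissible. To $E$ we attach the lattice $\cL_E=E\cap\Z^{2g}$ and the coisotropic subtorus
\[
X_E=\{\vx\in\TT^{2g}:~\e(\vn\cdot\vx)=1\text{ for all }\vn\in\cL_E\}.
\]
Let $\cM_A$ be the set of $A$-invariant probability measures of the form
\[
\mu=\sum_{E\text{ admissible}}\mu_E,
\]
where each $\mu_E$ is a nonnegative measure invariant under translation by $X_E$.

\begin{theorem}\label{thm:limits}
Let $A\in\Sp(2g,\Z)$ be ergodic. There is a set $\cN$ of density one such that the set of quantum limits along $\cN$ is exactly $\cM_A$. Moreover, every measure in $\cM_A$ is a quantum limit along every set of density one.
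\end{theorem}

None of the three assumptions of~\cite{KORS} is needed, and $A$ may have Jordan blocks. The second assertion shows that no other choice of $\cN$ gives a smaller set of limits. Under the assumptions of~\cite{KORS} the only admissible subspace is zero (see \S\ref{sec:rec}), so $\cM_A$ consists of Lebesgue measure.

For a different example, take $A=\operatorname{diag}(C,(C^{t})^{-1})$, where for every $k\ge1$ the matrices $C^k$ and $C^{-k}$ have distinct irreducible characteristic polynomials. The quantum limits along $\cN$ are then the measures
\[
w\,\nu_1\times d\vx_2+(1-w)\,d\vx_1\times\nu_2,\qquad 0\le w\le1,
\]
with arbitrary invariant probability measures $\nu_1,\nu_2$ on the two factors.

We call a frequency $\vn$ \emph{isotropic} if it lies in an admissible subspace. By Theorem~\ref{thm:limits}, the matrix elements of $\TN(\vn)$ do not decay for such $\vn$. For all other frequencies we give a rate. Let $P(N)$ be the prime factor of $N$ exceeding $\sqrt N$ if there is one, and let $P(N)=1$ otherwise. Put
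\[
\delta_1=1/32\qquad\text{and}\qquad\delta_g=2^{-12g-14},\quad g\ge2.
\]

\begin{theorem}\label{thm:rate}
Let $A\in\Sp(2g,\Z)$ be ergodic. There is a set $\cN$ of density one with the following property. If $f\in C^\infty(\TT^{2g})$ and $\widehat f(\vn)=0$ for all nonzero isotropic $\vn$, then
\[
\Delta_A(f,N)\le N^{o(1)}\left(N/P(N)\right)^{-1/12}P(N)^{-\delta_g}
\]
as $N\to\infty$ in $\cN$. In particular, $\Delta_A(f,N)\le N^{-\delta_g+o(1)}$.
\end{theorem}

In the setting of~\cite{KORS}, which includes the case $g=1$, the condition on $f$ is void. The exponent $1/12$ does not depend on the dimension. Thus, for every $g$, the bound $N^{-1/12+o(1)}$ holds on a set of density $1-\log2$. For $0<\delta\le1/24$, the bound $N^{-\delta+o(1)}$ holds on a set of density $1+\log(1-12\delta)$.

Unlike Theorem~\ref{thm:limits}, Theorem~\ref{thm:rate} is not expected to be sharp. We believe that an exponent independent of $g$ holds for almost all $N$, but we have not proved this. The only obstacle is the prime $P(N)$.

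\subsection{Plan of the proof}
The works~\cite{KR,Bou,OSV,KORS} bound matrix elements by counting solutions to congruences with matrix powers. We work instead with the commutator of $\TN(\vn)$ and $\TN(\vn'A^k)$, which by~\eqref{eq:weyl} is the scalar $\e_N(\omega(\vn,\vn'A^k))$.

\begin{itemize}
\item[(i)] If these scalars oscillate, then the product of the two time averages is small (Lemma~\ref{lem:comm}). Similar Gram matrix arguments bound expectations of Pauli and Weyl operators in~\cite{GHG,MH}. The idea that generic commutation phases restrict invariant states appears in~\cite{NT}.
\item[(ii)] For almost all $N$, any two time averages therefore either commute or almost annihilate each other. In the limit they generate a commutative algebra, whose spectrum gives the decomposition $\mu=\sum\mu_E$ (\S\ref{sec:rigid}).
\item[(iii)] For the converse we extend Kelmer's construction to torsion cosets of the tori $X_E$, and arrange that finitely many such states share an eigenvalue (\S\ref{sec:scars}).
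\item[(iv)] For the rate we separate the prime factors of $N$, as in~\cite{KR,Bou,KORS}. At $p\mid N$ the phases are multiplied by the inverse of $N/p$ modulo $p$. If $p\le\sqrt N$ we can average over this multiplier, which removes the dependence on $g$ (\S\ref{sec:pairs}).
\item[(v)] For the prime $P(N)$ we adapt the sum-product argument of Glibichuk and Konyagin~\cite{GlKo} (\S\ref{sec:primes}). It applies to all splitting types and does not use bounds for Mordell sums.
\end{itemize}

\subsection{Notation}
Implied constants may depend on $A$ and on a parameter $\eps$. The letter $p$ denotes a prime, $\ord(B,N)$ is the order of a matrix $B$ modulo $N$, and $\#\cS$ is the cardinality of $\cS$. Matrix norms are operator norms.

We use the standard fact that, given countably many sets of density one, there is a set of density one that is contained in each of them apart from finitely many elements.

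\section{Recurrence sequences and commutators}

\subsection{Recurrence sequences}\label{sec:rec}
Fix $m\ge1$ such that every root of unity which is a ratio of eigenvalues of $A$ has order dividing $m$. If $g=1$, we also require $A^m$ to have an eigenvalue of modulus greater than $32$. Put $B=A^m$. No eigenvalue of $B$, and no ratio of distinct eigenvalues of $B$, is a root of unity.

For $k\ge1$ the map $z\mapsto z^k$ is injective on the spectrum of $B$ and has nonzero derivative there. Hence $B$ is a polynomial in $B^k$, and the admissible subspaces are exactly the $B$-invariant rational isotropic subspaces. In particular, $\vn$ is isotropic if and only if $\omega(\vn,\vn B^k)=0$ for all $k$.

Let $\sS$ be the shift, $(\sS v)_k=v_{k+1}$, and let $f_B$ be the characteristic polynomial of $B$. A \emph{$B$-recurrence} is a sequence $(v_k)_{k\in\Z}$ with $f_B(\sS)v=0$. An example is $v_k=\omega(\vn,\vn'B^k)$. Over any field the $B$-recurrences form a space of dimension $2g$, on which
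\begin{equation}\label{eq:det}
\det(\sS^h-1)=\det(B^h-I).
\end{equation}

\begin{lemma}\label{lem:rec}
Let $v$ be a nonzero $B$-recurrence of integers.
\begin{itemize}
\item[(i)] There are $\rho_+,\rho_->1$ with $\log|v_{\pm k}|\sim k\log\rho_\pm$ as $k\to\infty$.
\item[(ii)] The number of $k$ at which $v$ takes a given value is bounded in terms of $g$.
\end{itemize}
\end{lemma}

\begin{proof}
The characteristic roots of $v$ form a Galois stable set of algebraic units which are not roots of unity. By Kronecker's theorem, their largest modulus $\rho_+$ exceeds $1$. The upper bound in (i) is clear. For the lower bound we use the theorem of Evertse and of van der Poorten and Schlickewei, proved in~\cite[Appendix]{FH}: a nondegenerate algebraic recurrence whose roots are algebraic integers of largest modulus $\rho>1$ satisfies $|v_k|\ge\rho^{(1-\eps)k}$ for every $\eps>0$ and all large $k$. The same argument applies to $(v_{-k})$.

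For (ii), note that $v_k-c$ is a nonzero nondegenerate recurrence of order at most $2g+1$. By Schmidt's theorem~\cite{Sch}, the number of its zeros is bounded in terms of the order.
\end{proof}

\subsection{A commutator inequality}

\begin{lemma}\label{lem:comm}
Let $R_i$, $R_j'$ be finitely many unitary operators satisfying $R_i^*R_j'=M_{ij}R_j'R_i^*$ for a scalar matrix $M=(M_{ij})$. Then, for all complex vectors $(a_i)$ and $(b_j)$,
\[
\Bigl\|\Bigl(\sum_i a_iR_i\Bigr)^*\Bigl(\sum_jb_jR_j'\Bigr)\Bigr\|\le\|M\|\,\|a\|_2\|b\|_2 .
\]
\end{lemma}

\begin{proof}
The matrix coefficient of this operator at unit vectors $\psi,\psi'$ is
\[
\sum_{i,j}M_{ij}\bigl\langle\overline{a_i}R_i^*\psi,\ \overline{b_j}(R_j')^*\psi'\bigr\rangle .
\]
Expand in an orthonormal basis, use the norm of $M$ in each coordinate, and apply the Cauchy inequality.
\end{proof}

\section{The algebra of time averages}\label{sec:rigid}

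\subsection{Averaging over $N$}
Given $L\ge1$, put
\[
D_N(\vn)=\frac1L\sum_{k=0}^{L-1}\TN(\vn B^k).
\]

\begin{lemma}\label{lem:orth}
There are integers $L=L(N)\to\infty$ and a set $\cN$ of density one such that $\|D_N(\vn)^*D_N(\vn')\|\to0$ along $\cN$ whenever the sequence $u_k=\omega(\vn,\vn'B^k)$ is not identically zero.
\end{lemma}

\begin{proof}
Fix $\vn,\vn'$ and an integer $C\ge2$. For $x=2^j$ and $x<N\le2x$, take $L=C^2j$. By Lemma~\ref{lem:comm} the norm is at most $\|M\|/L$, where $M=(\e_N(-u_{l-k}))_{0\le k,l<L}$. We have
\[
\|M\|^4\le\tr\,(MM^*)^2=\sum_{0\le k,k',l,l'<L}\e(w/N),
\]
where $w=u_{l-k}-u_{l-k'}+u_{l'-k'}-u_{l'-k}$.

With $\rho_\pm$ as in Lemma~\ref{lem:rec}, let $\gamma(\pm i)=i\log\rho_\pm$ for $i\ge0$. For any two of the four indices in $w$, some variable occurs in only one of them. Hence, for all but $O(L^4/C)$ quadruples, the values of $\gamma$ at the four indices are at least $L/C$ and differ from each other by at least $L/C$. For these quadruples Lemma~\ref{lem:rec}(i) shows that one term of $w$ dominates, and that $x^2\le|w|\le x^{O(C^2)}$ once $j$ is large.

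Van der Corput's estimate~\cite[Theorem~2.9]{GrKo} gives, for any fixed integer $q\ge0$,
\[
\sum_{x<N\le2x}\e(w/N)\ll_q x\left(|w|x^{-q-3}\right)^{1/(2^{q+2}-2)}+x^2/|w| .
\]
For $q$ large in terms of $C$ this is $o(x)$, uniformly in our range of $w$. So the mean of $(\|M\|/L)^4$ over $x<N\le2x$ is $O(1/C)+o(1)$, where the constants may depend on $\vn,\vn'$.

There are countably many pairs $\vn,\vn'$. If $C$ tends to infinity sufficiently slowly with $j$, then the mean tends to zero for every pair, and the result follows.
\end{proof}

\subsection{Decomposition of quantum limits}

\begin{prop}\label{prop:rigid}
For every ergodic $A$ there is a set of density one along which all quantum limits belong to $\cM_A$.
\end{prop}

\begin{proof}
Take $\cN$ from Lemma~\ref{lem:orth}, and let $\mu$ be the limit of eigenfunctions $\psi_N$, $N\in\cN'\subseteq\cN$. Consider the $C^*$-algebra of bounded sequences of operators on $\cH_N$, $N\in\cN'$, modulo the sequences that tend to zero in norm. Let $d(\vn)$ be the class of $(D_N(\vn))_N$. Then
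\[
d(\mathbf 0)=1,\qquad d(-\vn)=d(\vn)^*,\qquad d(\vn B)=d(\vn).
\]
If $\omega(\vn,\vn'B^k)=0$ for all $k$, then $d(\vn)$ and $d(\vn')$ commute by~\eqref{eq:weyl}. Otherwise Lemma~\ref{lem:orth} gives
\begin{equation}\label{eq:annih}
d(\vn)d(\vn')=d(\vn')d(\vn)=0 .
\end{equation}
So the $d(\vn)$ generate a commutative unital $C^*$-algebra, which we identify with $C(\Omega)$ for a compact space $\Omega$.

The limit of $\langle\,\cdot\,\psi_N,\psi_N\rangle$ along a free ultrafilter is a state on $C(\Omega)$, that is, a probability measure $\pi$ on $\Omega$. Since $\psi_N$ is an eigenfunction, $D_N(\vn)$ and $\TN(\vn)$ have the same expectation in $\psi_N$. Thus
\begin{equation}\label{eq:disint}
\int\e(\vn\cdot\vx)\,d\mu=\int_\Omega d(\vn)(s)\,d\pi(s).
\end{equation}

For fixed $c_i$ and $\vn_i$, let $R=\sum_ic_i\TN(\vn_i)$. By~\eqref{eq:weyl} and~\eqref{eq:egorov}, the element $\sum_{i,j}c_i\overline{c_j}\,d(\vn_i-\vn_j)$ is the class of $L^{-1}\sum_{k<L}U^{-mk}R^*RU^{mk}$, and so it is positive. By Bochner's theorem, for each $s\in\Omega$ there is a probability measure $\mu_s$ with $\int\e(\vn\cdot\vx)\,d\mu_s=d(\vn)(s)$ for all $\vn$.

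Let $E(s)$ be the span of the $\vn$ with $d(\vn)(s)\ne0$. It is $B$-invariant, and it is isotropic by~\eqref{eq:annih}. Thus $E(s)$ is admissible and $\mu_s$ is invariant under $X_{E(s)}$. There are countably many rational subspaces $E$, and the sets $\{s:E(s)\subseteq E\}$ are closed. Hence the sets $\Omega_E=\{s:E(s)=E\}$ are Borel. By~\eqref{eq:disint} we have $\mu=\sum_E\mu_E$ with $\mu_E=\int_{\Omega_E}\mu_s\,d\pi(s)$.
\end{proof}

\section{States on coisotropic tori}\label{sec:scars}

In this section we assume that there is a nonzero admissible subspace. A \emph{leaf} is a coset $X=\vx+X_E$, where $\vx$ is a torsion point and $E$ is a maximal admissible subspace. The map $A$ permutes the leaves, and each leaf has a finite minimal period $t(X)$. Let $\nu_X$ be the Haar probability measure on $X$, and put
\[
\overline\nu_X=\frac1{t(X)}\sum_{0\le j<t(X)}\nu_{A^jX}.
\]

\subsection{Approximation by leaves}

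\begin{lemma}\label{lem:dense}
Every $\mu\in\cM_A$ is a weak limit of finite convex combinations of measures $\overline\nu_X$ with $m\mid t(X)$.
\end{lemma}

\begin{proof}
Since $E\subseteq E'$ implies $X_{E'}\subseteq X_E$, we may assume that only maximal $E$ occur in $\mu=\sum\mu_E$. Averaging over the powers of $B$ and passing to a limit, we may also assume that each $\mu_E$ is $B$-invariant. As $\mu=m^{-1}\sum_{j<m}A^j_*\mu$, it is enough to approximate $m^{-1}\sum_{j<m}A^j_*\nu$ for a probability measure $\nu$ invariant under $B$ and $X_E$. We view $\nu$ as a measure on the nonzero torus $Y=\TT^{2g}/X_E$, on which $B$ is ergodic.

Let $j$ be a proper divisor of $m$ with $EA^j=E$, and let $q$ be a prime dividing $m/j$. The automorphism $A^j$ of $Y$ has infinite order, so its order modulo $q^a$ is divisible by $q$ for large $a$. Hence some torsion point of $Y$ has $A^j$-period divisible by $q$. The $B$-orbit of this point is not $A^j$-invariant. Therefore the $A^j$-invariant measures form a proper closed affine subset of the $B$-invariant probability measures on $Y$, and this subset is nowhere dense.

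By a theorem of Marcus~\cite{Mar}, the measures on periodic orbits are dense among the invariant probability measures of any ergodic toral automorphism. So we can approximate $\nu$ by the uniform measure on a periodic $B$-orbit $O\subseteq Y$ that is not invariant under any of the above $A^j$. A point of $O$ is a leaf $X$. For $j=\gcd(t(X),m)$ we have $A^jX\in O$, so $A^j$ preserves $E$ and $O$. Thus $j=m$. Averaging the measure on $O$ over $A^0,\dots,A^{m-1}$ gives $\overline\nu_X$.
\end{proof}

\subsection{A common eigenvalue}
Let $X=\vx+X_E$ be a leaf and let $N$ be even, with $N\vx\in\Z^{2g}$. By~\eqref{eq:weyl}, the map $\vv\mapsto\TN(\vv)$ is a representation of $\cL_E/N\cL_E$. The operator
\[
\Pi_X=N^{-\dim E}\sum_{\vv\in\cL_E/N\cL_E}\e(-\vv\cdot\vx)\TN(\vv)
\]
is the orthogonal projection onto the space where each $\TN(\vv)$, $\vv\in\cL_E$, acts as $\e(\vv\cdot\vx)$. By~\eqref{eq:egorov} we have $U\Pi_XU^*=\Pi_{AX}$.

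\begin{lemma}\label{lem:common}
Given leaves $X_1,\dots,X_s$, there is $Q\ge1$ with the following property. For every multiple $N$ of $Q$, the operator $U^m$ has an eigenfunction $\varphi$ with $\Pi_{X_i}\varphi\ne0$ for all $i$.
\end{lemma}

\begin{proof}
Write $X_i=\vx_i+X_{E_i}$ and $\cL_i=\cL_{E_i}$, and choose $d$ with $d\vx_i\in\Z^{2g}$ for all $i$. Let $E_1^\perp$ be the orthogonal of $E_1$ for $\omega$. The space $E_1+(E_i\cap E_1^\perp)$ is admissible, so it equals $E_1$. Thus the map $\cL_i\to\operatorname{Hom}(\cL_1,\Z)$ defined by $\omega$ has kernel $\cL_i\cap\cL_1$. By the Smith normal form there is $d_0\ge1$ such that, for all $i$ and all multiples $N'$ of $d_0$,
\begin{equation}\label{eq:smith}
\vv\in\cL_i,\quad\omega(\vv,\cL_1)\subseteq N'\Z\quad\Longrightarrow\quad\vv\in(\cL_i\cap\cL_1)+\frac{N'}{d_0}\cL_i .
\end{equation}
Put $Q=2(dd_0)^2$, let $Q\mid N$, and define
\[
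\Gamma=\{\vy\in(dd_0)^{-1}\Z^{2g}:~d\,\omega(\vy,\cL_1)\subseteq\Z\}\supseteq d^{-1}\Z^{2g}.
\]

By~\eqref{eq:weyl}, the operators $\TN(d\vv)\TN(N\vy)$ with $\vv\in\cL_1$ and $\vy\in\Gamma$ form a finite abelian group $\cG$, which is normalized by $U^m$. Such an operator has trace zero unless $d\vv+N\vy=N\mathbf j$ with $\mathbf j\in\Z^{2g}$. In that case it equals
\[
\e(N\omega(\mathbf j,\vy)/2)\TN(N\mathbf j)=I .
\]
Hence the space of $\cG$-invariant vectors has dimension $N^g/\#\cG>0$. It is preserved by $U^m$, so it contains a normalized eigenfunction $\varphi$ of $U^m$.

Let $\vv\in\cL_i$ satisfy $\langle\TN(\vv)\varphi,\varphi\rangle\ne0$. Then $\TN(\vv)$ commutes with $\cG$. This forces $\vv\in d\cL_i$ and $d\,\omega(\vv,\cL_1)\subseteq N\Z$. Applying~\eqref{eq:smith} to $\vv/d$ with $N'=N/d^2$, we obtain
\[
\vv=d\vv_0+N\vy,\qquad\vv_0\in\cL_i\cap\cL_1,\quad\vy\in(dd_0)^{-1}\cL_i .
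\]
Here $d\,\omega(\vy,\cL_1)=(d/N)\,\omega(\vv,\cL_1)\subseteq\Z$, so $\vy\in\Gamma$. As $E_i$ is isotropic, $\TN(\vv)=\TN(d\vv_0)\TN(N\vy)\in\cG$. Also $\e(\vv\cdot\vx_i)=1$.

We conclude that every nonzero term in the sum for $\langle\Pi_{X_i}\varphi,\varphi\rangle$ equals $1$. The term $\vv=\mathbf 0$ is one of them.
\end{proof}

\section{Commutation phases and exponential sums}\label{sec:pairs}

We now prepare the proof of Theorem~\ref{thm:rate}. Let $p$ be an odd prime and let $\theta:\Z\to\F_p$ be an odd sequence. A \emph{$\theta$-pair} is a pair $(V,W)$ of unitary operators on a finite dimensional Hilbert space such that $W_k=V^{-k}WV^k$ satisfy
\[
W_kW_l=\e_p(\theta_{l-k})W_lW_k,\qquad k,l\in\Z .
\]
Let $F(\theta)=F_p(\theta)$ be the supremum of $|\langle W\psi,\psi'\rangle|$ over all $\theta$-pairs and all unit eigenvectors $\psi,\psi'$ of $V$. We put $F(\theta)=0$ if there is no such pair.

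\subsection{Sums and differences of phases}
Put $\partial_j=2-\sS^j-\sS^{-j}$. Given $K\ge1$, we write $\E_j$ for the expectation when $j$ takes each integer value in $(-K,K)$ with probability $(K-|j|)/K^2$.

\begin{lemma}\label{lem:F}
We have $F(0)=1$, $F(-\theta)=F(\theta)$ and $F(\theta+\theta')\ge F(\theta)F(\theta')$. For any finite family of odd sequences $\theta^{(i)}$,
\begin{equation}\label{eq:joint}
\E_j\prod_iF(\partial_j\theta^{(i)})\ge\prod_iF(\theta^{(i)})^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first three assertions follow by taking the trivial pair, the complex conjugate pair and the tensor product of pairs.

Let $(V,W)$ be a $\theta$-pair and put $a=\langle W\psi,\psi'\rangle$. There is $z$ with $|z|=1$ such that $z^k\langle W_k\psi,\psi'\rangle=a$ for all $k$. Since $\langle W_k\psi,W_l\psi\rangle$ depends only on $k-l$, we have
\begin{equation}\label{eq:avg}
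|a|^2\le\Bigl\|\frac1K\sum_{k=0}^{K-1}z^kW_k\psi\Bigr\|^2=\E_j\,z^j\langle W_0^*W_j\psi,\psi\rangle .
\end{equation}
The commutation relations show that $(V,W_0^*W_j)$ is a $\partial_j\theta$-pair. Now apply~\eqref{eq:avg} to a tensor product of $\theta^{(i)}$-pairs, with product eigenvectors. The last matrix coefficient is then a product of factors bounded by $F(\partial_j\theta^{(i)})$.
\end{proof}

\subsection{Reduction to an exponential sum}

\begin{lemma}\label{lem:six}
For every $K\ge1$,
\[
F(\theta)^6\le K^{-3}\sum_{\substack{|k_1|,\dots,|k_4|<K\\k_1+k_2=k_3+k_4}}\e_p(\theta_{k_1}+\theta_{k_2}-\theta_{k_3}-\theta_{k_4}).
\]
\end{lemma}

\begin{proof}
Take $V,W,\psi,\psi',a$ as above and put $c_\pm(j)=\langle W_j^{\pm1}\psi,W_0^{\pm1}\psi\rangle$. The commutation relations give $c_\pm(j)=\e_p(-\theta_j)c_\mp(-j)$. The functions
\[
G_\pm(\alpha)=\frac1K\Bigl\|\sum_{k=0}^{K-1}\e(k\alpha)W_k^{\pm1}\psi\Bigr\|^2=\sum_{|j|<K}\Bigl(1-\frac{|j|}K\Bigr)c_\pm(j)\e(j\alpha)
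\]
are nonnegative and have integral $1$ over $[0,1]$. With
\[
S(\alpha)=\sum_{|j|<K}\e_p(-\theta_j)\e(j\alpha)
\]
they satisfy $G_\pm(\alpha)=\int_0^1G_\mp(\beta)S(\alpha+\beta)\,d\beta$.

Let $H$ be the maximum of $G_+$ and $G_-$. Then $\|G_\pm\|_{4/3}\le H^{1/4}$, so H\"older's inequality gives $H\le H^{1/4}\|S\|_4$. On the other hand, $H\ge K|a|^2$ by~\eqref{eq:avg}. Hence $|a|^6\le K^{-3}\|S\|_4^4$, which is the claim.
\end{proof}

\subsection{A mean value estimate}

\begin{lemma}\label{lem:mean}
Let $y\ge2$ and let $v$ be a nonzero odd $B$-recurrence of integers with $|v_k|\le\exp(O(y^{1/2}))$ for $|k|\le y^{1/2}$. Then
\[
\sum_{y<p\le2y}\frac1p\sum_{r\in\F_p}F_p(rv)^6\ll y^{1/2}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:six} with $K=\lfloor y^{1/2}\rfloor$. The mean over $r$ is at most $K^{-3}$ times the number of quadruples with $k_1+k_2=k_3+k_4$ for which $p$ divides $w=v_{k_1}+v_{k_2}-v_{k_3}-v_{k_4}$.

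Put $h=k_1-k_3$. The equation $w=0$ says that $(\sS^h-1)v$ takes the same value at $k_2$ and $k_3$. If $h\ne0$, this sequence is nonzero by~\eqref{eq:det}, so Lemma~\ref{lem:rec}(ii) leaves $O(1)$ choices of $k_3$ for given $h$ and $k_2$. Hence $w=0$ for $O(K^2)$ quadruples. For each of the other $O(K^3)$ quadruples, $w$ has $O(K)$ prime factors. The sum is therefore $O(K^{-3}(yK^2+K^4))=O(y^{1/2})$.
\end{proof}

\section{Bounds for almost all primes}\label{sec:primes}

The following bound is weaker than the one implicit in Lemma~\ref{lem:mean}, but it holds for every multiplier $r$.

\begin{prop}\label{prop:primes}
Let $0<\eps\le1/(200g)$ and let $y$ be large. Suppose that $\vn$ is not isotropic and $\|\vn\|\le\exp(y^{1/2})$. Put $u_k=\omega(\vn,\vn B^k)$. Then, for all but $O(y^{1-\eps})$ primes $p\in(y,2y]$,
\[
F_p(ru)\le p^{-\delta_g+\eps},\qquad r\in\F_p^* .
\]
\end{prop}

Put $K=\lfloor y^{1/2-\eps}\rfloor$. In the usual way (compare~\cite[Lemma~5.1]{KORS}), we first discard the $O(K^2)$ primes that divide $\det(B^h-I)$ for some $1\le h\le2K$.

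\subsection{The case $g\ge2$}
Let $\cV$ be the space of odd $B$-recurrences over $\F_p$. Such a sequence is determined by $\theta_1,\dots,\theta_g$, so $\#\cV\le p^g$. The operators $\partial_j$ act on $\cV$, and
\[
\partial_j-\partial_{j'}=-\sS^{-j}(\sS^{j+j'}-1)(\sS^{j-j'}-1).
\]
By~\eqref{eq:det}, for distinct $|j|,|j'|<K$ this operator is injective, both on $\cV$ and on the $B$-recurrences of integers.

Let $j,j'$ be independent, with the distribution from \S\ref{sec:pairs}. Then $\Prob(|j|=|j'|)\le2/K$. Apply Lemma~\ref{lem:mean} to $(\partial_j-\partial_{j'})u$ for $|j|\ne|j'|$. After discarding $O(y^{1-\eps})$ more primes, we may assume that
\begin{equation}\label{eq:line}
\frac1p\sum_{a\in\F_p}\E_{j,j'}F\bigl(a(\partial_j-\partial_{j'})u\bigr)^6\le p^{-1/2+2\eps}.
\end{equation}

Define $\ell(\theta)\in[0,\infty]$ by $F(\theta)=p^{-\ell(\theta)}$, and put
\[
\cS(s)=\{\theta\in\cV:~\ell(\theta)\le s\}.
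\]
By Lemma~\ref{lem:F}, $\cS(s)\pm\cS(s')\subseteq\cS(s+s')$.

\begin{lemma}\label{lem:growth}
Suppose that $\vartheta=ru$ satisfies $\ell(\vartheta)\le\delta_g$ for some $r\in\F_p^*$. Then, for $40\delta_g\le s\le1/100$,
\[
\#\cS(2s)\,\#\cS(32s)\ge p^{1/2-2\eps-54s}\,(\#\cS(s))^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $p^s\ge2$. Let $\Phi(j)$ be the mean of $F(\partial_j\theta)$ over $\theta\in\cS(s)$, and let
\[
\cJ=\{j:~\ell(\partial_j\vartheta)\le s/2,\ \Phi(j)\ge p^{-10s}\}.
\]
For $\eta\in\cS(3s)$, the inequality~\eqref{eq:joint} gives
\[
\E_j\,F(\partial_j\vartheta)^{20}F(\partial_j\eta)\Phi(j)\ge p^{-40\delta_g-8s}\ge2p^{-10s}.
\]
All factors lie in $[0,1]$, so their product is at least $p^{-10s}$ with probability at least $p^{-10s}$. Hence
\begin{equation}\label{eq:popular}
\Prob\bigl(j\in\cJ,\ \partial_j\eta\in\cS(10s)\bigr)\ge p^{-10s},\qquad\eta\in\cS(3s).
\end{equation}

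For $a\in\F_p$ put
\[
\kappa(a)=\Prob\bigl(j,j'\in\cJ,\ a(\partial_j-\partial_{j'})\vartheta\in\cS(2s)\bigr),
\]
and let $\tau=p^{-1/2+2\eps+12s}$. By~\eqref{eq:popular} with $\eta=0$, we have $\kappa(0)\ge p^{-20s}>\tau$. By~\eqref{eq:line} and Markov's inequality, $\kappa(a)\le\tau$ for some $a$. So we can choose $a$ with
\[
\kappa(a)>\tau\ge\kappa(a+1).
\]
Since $\tau>2/K$, there are $h,h'\in\cJ$ with $|h|\ne|h'|$ such that $b=\partial_h-\partial_{h'}$ satisfies $ab\vartheta\in\cS(2s)$. Put $\xi=(a+1)\vartheta$. Then
\[
\eta=b\xi=ab\vartheta+\partial_h\vartheta-\partial_{h'}\vartheta\in\cS(3s).
\]
Let $\cI=\{j\in\cJ:~\partial_j\eta\in\cS(10s)\}$. By~\eqref{eq:popular}, $\Prob(\cI)\ge p^{-10s}$.

For $j\in\cJ$, the set $\cS_j=\{\theta\in\cS(s):~\partial_j\theta\in\cS(11s)\}$ has at least $p^{-11s}\#\cS(s)$ elements, because $\Phi(j)\ge2p^{-11s}$. All differences of elements of $\cS(s)$ lie in $\cS(2s)$. Hence there is $\sigma\in\cV$ such that $\cS^*=\cS_h\cap(\cS_{h'}+\sigma)$ satisfies
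\begin{equation}\label{eq:Sstar}
\#\cS^*\ge p^{-22s}(\#\cS(s))^2/\#\cS(2s).
\end{equation}

Consider $\theta+\partial_j\xi$, where $\theta$ is uniform in $\cS^*$ and $j$ is conditioned to lie in $\cI$. Two independent samples can agree only if $(\partial_j-\partial_{j'})\xi\in\cS(2s)$. So they agree with probability at most
\[
\frac{\kappa(a+1)}{\Prob(\cI)^2\,\#\cS^*}\le\frac{\tau p^{20s}}{\#\cS^*}.
\]
Thus $\theta+\partial_j\xi$ takes at least $\tau^{-1}p^{-20s}\#\cS^*$ values. On the other hand, $b$ is injective and
\[
b(\theta+\partial_j\xi)+\partial_{h'}\sigma=\partial_h\theta-\partial_{h'}(\theta-\sigma)+\partial_j\eta\in\cS(32s).
\]
Therefore $\#\cS(32s)\ge\tau^{-1}p^{-20s}\#\cS^*$, and~\eqref{eq:Sstar} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primes} for $g\ge2$]
Suppose that $\ell(ru)\le\delta_g$ for some $r\ne0$. Put $s_i=40\cdot2^i\delta_g$ and write $\#\cS(s_i)=p^{h_i}$, so that $0\le h_i\le g$. We have $s_{12g}=40\cdot2^{-14}<1/400$. Lemma~\ref{lem:growth} gives
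\[
h_{i+1}+h_{i+5}-2h_i\ge1/2-2\eps-54s_i,\qquad0\le i\le12g .
\]
The left sides telescope and add up to at most $6g$. The right sides add up to at least $6g+0.5-0.13-0.27$. This is a contradiction.
\end{proof}

\subsection{The case $g=1$}

\begin{proof}[Proof of Proposition~\ref{prop:primes} for $g=1$]
We have $u_1\ne0$, since $\vn$ is not an eigenvector of $B$. We discard the $O(y^{1/2})$ primes dividing $u_1$. Then $\vn,\vn B$ is a basis modulo $p$, and $t=\ord(B,p)>2K$.

Let $J=\lfloor y^{1/4}\rfloor$. For $\vk=(k_1,\dots,k_4)\in\Z^4$ put
\[
f_\vk(Z)=-Z^{k_1}+Z^{k_2}-Z^{k_3}+Z^{k_4}
\]
and
\[
q(\vk)=\det f_\vk(B)=f_\vk(\lambda)f_\vk(1/\lambda),
\]
where $\lambda$ is the eigenvalue of $B$ with $|\lambda|>32$. Call $\vk\in[0,J)^4$ \emph{generic} if the twelve differences $k_i-k_j$, $i\ne j$, are distinct. All but $O(J^3)$ of these vectors are generic.

A nonzero integer Laurent polynomial whose coefficients have absolute values adding up to at most $32$ does not vanish at $\lambda$. So $q(\vk)=q(\vk')$ implies $f_\vk(Z)f_\vk(1/Z)=f_{\vk'}(Z)f_{\vk'}(1/Z)$. For generic $\vk,\vk'$ this means that the two sets of differences coincide, which leaves $O(J)$ choices of $\vk'$ for each $\vk$. A nonzero difference $q(\vk)-q(\vk')$ has $O(J)$ prime factors.

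Let $\pi_p(c)$ be $J^{-4}$ times the number of generic $\vk$ with $q(\vk)\equiv c\bmod p$. We have shown that
\[
\sum_{y<p\le2y}\sum_{c\in\F_p}\pi_p(c)^2\ll yJ^{-3}+J\ll y^{1/4}.
\]
After discarding $O(y^{1-\eps})$ primes, we may assume that
\begin{equation}\label{eq:coll}
\sum_{c\in\F_p}\pi_p(c)^2\le p^{-3/4+\eps}.
\end{equation}

Take an $ru$-pair $(V,W)$, and let $a=\langle W\psi,\psi'\rangle$. Put $D=J^{-1}\sum_{k<J}z^kW_k$, with $z$ as in~\eqref{eq:avg}, and $R_\vk=W_{k_1}^*W_{k_2}W_{k_3}^*W_{k_4}$. Then
\begin{equation}\label{eq:fourth}
|a|^4\le\|D\psi\|^4\le\|D^*D\psi\|^2\le J^{-4}\sum_{\vk\in[0,J)^4}|\langle R_\vk\psi,\psi\rangle| .
\end{equation}
For each $c\ne0$ with $\pi_p(c)>0$, choose a generic $\vk$ with $q(\vk)\equiv c$ that maximizes $|\langle R_\vk\psi,\psi\rangle|$, and call the maximum $\phi_c$. The $t$ shifts $\vk+(j,j,j,j)$, $0\le j<t$, give the same value $\phi_c$.

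Label $R_\vk$ by the vector $\vn f_\vk(B)\in\F_p^2$. The label determines the matrix $f_\vk(B)$ modulo $p$. For the shifts just chosen, this matrix determines $c$, and then also $j$ because it is invertible. So all their labels are distinct. Operators with labels $\vv,\vv'$ have commutator $\e_p(r\omega(\vv,\vv'))$, and the $p^2\times p^2$ matrix with these entries has norm $p$. By Lemma~\ref{lem:comm}, a linear combination of the chosen operators with coefficient vector $b$ has norm at most $p^{1/2}\|b\|_2$. By duality,
\[
t\sum_c\phi_c^2\le p .
\]
Now~\eqref{eq:coll}, \eqref{eq:fourth} and the Cauchy inequality give
\[
|a|^4\ll J^{-1}+\pi_p(0)+(p/t)^{1/2}p^{-3/8+\eps/2}\ll p^{-1/8+\eps}.\qedhere
\]
\end{proof}

\section{Anatomy of integers}

\subsection{A Chinese Remainder Theorem}
For an odd prime $p$ dividing $N$ exactly once, put
\[
d_p(N)=\gcd\bigl(\ord(B,p),\ord(B,2N/p)\bigr),
\]
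and let $r_p(N)$ be the inverse of $N/p$ modulo $p$. The next lemma is a form of the tensor product argument of~\cite[\S\S2--3]{KORS}.

\begin{lemma}\label{lem:crt}
Let $p_1,\dots,p_s$ be distinct odd primes dividing $N$ exactly once, and let $u_k=\omega(\vn,\vn B^k)$. For normalized eigenfunctions $\psi,\psi'$ of $U$ we have
\[
|\langle\TN(\vn)\psi,\psi'\rangle|\le\prod_{i=1}^sd_{p_i}(N)\,F_{p_i}(r_{p_i}(N)u).
\]
\end{lemma}

\begin{proof}
Put $V=U^m$, $q_0=2N/(p_1\cdots p_s)$ and $q_i=p_i$ for $i\ge1$. Let $t_i=\ord(B,q_i)$. Choose integers $\iota_i$ congruent to $1$ modulo $q_i$ and to $0$ modulo $2N/q_i$. By~\eqref{eq:weyl}, $\TN(\vn)$ is the product of the operators $W^{(i)}=\TN(\iota_i\vn)$, $0\le i\le s$. For $i\ge1$ we have $\e_N(\iota_i^2u_k)=\e_{p_i}(r_{p_i}(N)u_k)$, so $(V,W^{(i)})$ is an $r_{p_i}(N)u$-pair modulo $p_i$.

The sequence $V^{-k}W^{(i)}V^k$ has period $t_i$. Hence we can write
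\[
W^{(i)}=\sum_{\zeta^{t_i}=1}W^{(i)}(\zeta),\qquad V^{-1}W^{(i)}(\zeta)V=\zeta W^{(i)}(\zeta).
\]
The operator $W^{(i)}(\zeta)$ is the direct sum of the compressions of $W^{(i)}$ from the $\alpha$-eigenspace of $V$ to the $\alpha/\zeta$-eigenspace, over all eigenvalues $\alpha$. Its norm is therefore at most $1$ for $i=0$, and at most $F_{p_i}(r_{p_i}(N)u)$ for $i\ge1$.

In $\langle\prod_iW^{(i)}\psi,\psi'\rangle$, only the tuples $(\zeta_0,\dots,\zeta_s)$ with one particular product contribute. In such a tuple $\zeta_i$ is determined up to a root of unity whose order divides both $t_i$ and the least common multiple of the other $t_j$. This leaves at most $d_{p_i}(N)$ choices for each $i\ge1$, and then $\zeta_0$ is determined.
\end{proof}

\subsection{Greatest common divisors of orders}
Put $z=(\log x)^6$. Write $N=N_0N_1$, where $N_0$ is the part of $N$ composed of primes $p\le z$.

\begin{lemma}\label{lem:anatomy}
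For all but $o(x)$ integers $N\le x$, the number $N_1$ is squarefree and
\[
N_0\prod_{p\mid N_1}d_p(N)\le\exp\left((\log\log x)^3\right).
\]
\end{lemma}

\begin{proof}
There are $O(x/z)$ integers $N\le x$ for which $N_1$ is not squarefree. Also
\[
\sum_{N\le x}\log N_0\le x\sum_{p\le z}\frac{\log p}{p-1}\ll x\log\log x .
\]
By Markov's inequality it is enough to prove that
\begin{equation}\label{eq:gcd}
\sum_{M\le x/z}\ \sum_{z<p\le x/M}\log\gcd\bigl(\ord(B,p),\ord(B,2M)\bigr)\ll x(\log\log x)^2 .
\end{equation}

Fix $M$, and put $Y=x/M\ge z$ and $t=\ord(B,2M)$, so that $\log t\ll\log x$. For $p>2g$ the order of $B$ modulo $p$ divides $p(p^k-1)$, where $k=(2g)!$. The inner sum is thus at most
\[
\log t+\sum_{q\mid t}\Lambda(q)\,\#\{p\le Y:~p^k\equiv1\bmod q\},
\]
where $\Lambda$ is the von Mangoldt function. Modulo a prime power $q$, the congruence has at most $2k$ solutions. For $q\le z^{1/2}$ the Brun--Titchmarsh inequality~\cite[Theorem~6.6]{IK} bounds the cardinality by $O(Y/(q\log Y))$. For larger $q$ it is trivially $O(Yz^{-1/2})$. So the inner sum is
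\[
\ll\log x+\frac{Y\log\log x}{\log Y}+\frac{Y\log x}{z^{1/2}},
\]
and summing over $M$ gives~\eqref{eq:gcd}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:limits} and~\ref{thm:rate}}

\subsection{Proof of Theorem~\ref{thm:limits}}
By Proposition~\ref{prop:rigid}, it remains to show that every $\mu\in\cM_A$ is a quantum limit along a given set $\cN'$ of density one. If zero is the only admissible subspace, this also follows from Proposition~\ref{prop:rigid}, so we assume otherwise.

The set of quantum limits along $\cN'$ is weakly closed. By Lemma~\ref{lem:dense}, we may therefore assume that
\[
\mu=\sum_{i=1}^sw_i\overline\nu_{X_i},
\]
where the leaves $X_i=\vx_i+X_{E_i}$ lie in distinct $A$-orbits and their periods $t_i$ are divisible by $m$.

Take $Q$ from Lemma~\ref{lem:common}. We let $N$ run through those multiples of $Q$ in $\cN'$ which also lie in the sets given by Proposition~\ref{prop:rigid} for the matrices $A^{t_1},\dots,A^{t_s}$. These matrices have the same admissible subspaces as $A$, and there are infinitely many such $N$.

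Let $\varphi$ be given by Lemma~\ref{lem:common}, and write its eigenvalue as $\zeta^m$. Put $\varphi_i=\Pi_{X_i}\varphi/\|\Pi_{X_i}\varphi\|$. Since $U^{t_i}$ commutes with $\Pi_{X_i}$ and $m\mid t_i$, we have $U^{t_i}\varphi_i=\zeta^{t_i}\varphi_i$. Hence
\begin{equation}\label{eq:psi}
\psi=\sum_{i=1}^s\sqrt{w_i/t_i}\sum_{0\le j<t_i}\zeta^{-j}U^j\varphi_i
\end{equation}
satisfies $U\psi=\zeta\psi$.

Let $\nu$ be a limit measure of the $\varphi_i$, for a fixed $i$. Its integral against $\e(\vv\cdot\vx)$ is $\e(\vv\cdot\vx_i)$ for every $\vv\in\cL_{E_i}$, so it is supported on $X_i$. By Proposition~\ref{prop:rigid} for $A^{t_i}$, we can write $\nu=\sum\nu_E$ with $\nu_E$ invariant under $X_E$. If $\nu_E\ne0$, then $X_E\subseteq X_{E_i}$, that is, $E\supseteq E_i$. By maximality $E=E_i$, and so $\nu=\nu_{X_i}$. It follows that $U^j\varphi_i$ has limit measure $\nu_{A^jX_i}$.

The leaves $A^jX_i$ occurring in~\eqref{eq:psi} are distinct. Two distinct leaves are either disjoint or, by maximality, meet in a set of smaller dimension than both. Their Haar measures are therefore mutually singular. If normalized states $\phi,\phi'$ have limit measures $\nu,\nu'$, then for all smooth $f,h$ we obtain from~\eqref{eq:weyl}
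\[
\limsup_N|\langle\Op(f)\phi,\phi'\rangle|\le\|fh\|_{L^2(\nu)}+\|f(1-h)\|_{L^2(\nu')}.
\]
For mutually singular measures, a suitable $h$ makes the right side arbitrarily small. Thus all cross terms coming from~\eqref{eq:psi} tend to zero. We conclude that $\|\psi\|\to1$ and that $\psi/\|\psi\|$ has limit measure $\mu$. \qed

\subsection{Proof of Theorem~\ref{thm:rate}}
Fix $0<\eps\le1/(200g)$ and consider $x/2<N\le x$. Let $\vn$ be a frequency that is not isotropic, with
\begin{equation}\label{eq:range}
\|\vn\|\le x^{\eps^2/(4g)},
\end{equation}
and put $u_k=\omega(\vn,\vn B^k)$. Lemma~\ref{lem:mean} and Proposition~\ref{prop:primes} apply to $u$ for all $y\ge z=(\log x)^6$.

For $z<p\le\sqrt x$, call $r\in\F_p$ \emph{bad} if $F_p(ru)>p^{-1/12+\eps}$, and let $\beta_p$ be the proportion of bad residues. By Lemma~\ref{lem:mean},
\begin{equation}\label{eq:beta}
\sum_{y<p\le2y}\beta_p\ll y^{1-6\eps},\qquad y\ge z,
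\end{equation}
where we put $\beta_p=0$ for $p>\sqrt x$.

Suppose that the primes $p\in(z,\sqrt x\,]$ which divide $N$ exactly once and have a bad $r_p(N)$ have product greater than $x^\eps$. Then some subproduct $d$ lies in $(x^\eps,\sqrt x\,]$: take one prime exceeding $x^\eps$ if possible, and otherwise multiply primes until the product first exceeds $x^\eps$. For a given $d$, the cofactor $N/d$ lies in one of at most $d\prod_{p\mid d}\beta_p$ classes modulo $d$. Each class contains at most $2x/d^2$ positive integers up to $x/d$. The number of such $N$ is therefore at most
\[
2x\sum_{d>x^\eps}\frac1d\prod_{p\mid d}\beta_p\le2x^{1-\eps^2}\prod_{p>z}\left(1+\beta_pp^{\eps-1}\right)\ll x^{1-\eps^2},
\]
by~\eqref{eq:beta}, where $d$ runs over squarefree integers with all prime factors above $z$. We discard these $N$. We also discard the $O(x^{1-\eps/2})$ multiples of the primes $p>\sqrt x$ that are exceptional in Proposition~\ref{prop:primes}.

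There are $O(x^{\eps^2/2})$ frequencies satisfying~\eqref{eq:range}, so we can do this for all of them and discard only $o(x)$ integers. Finally, we discard the exceptions in Lemma~\ref{lem:anatomy}.

For the remaining $N$ we apply Lemma~\ref{lem:crt} to all prime factors of $N_1$, using $F\le1$ at the primes with a bad residue. A prime factor above $\sqrt x$ can only be $P(N)$, and $\delta_g<1/12$. We obtain, for large $x$,
\[
|\langle\TN(\vn)\psi,\psi'\rangle|\le N^{2\eps}(N/P(N))^{-1/12}P(N)^{-\delta_g}
\]
for all normalized eigenfunctions $\psi,\psi'$ and all $\vn$ as above. The frequencies outside the range~\eqref{eq:range} contribute $O_{f,\eps}(N^{-1})$ to $\Delta_A(f,N)$, because $f$ is smooth. So there is a set $\cN_\eps$ of density one, independent of $f$, on which
\[
\Delta_A(f,N)\ll_{f,\eps}N^{2\eps}(N/P(N))^{-1/12}P(N)^{-\delta_g}.
\]
It remains to choose a set $\cN$ of density one such that $\cN\setminus\cN_{1/k}$ is finite for every integer $k\ge200g$. \qed

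\end{document}
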